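\documentclass[reqno,11pt]{article}
\usepackage{a4wide,amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bx}{\mathbf x}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ip}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\pf}[1]{\noindent\underline{Proof of #1}. }
\newcommand{\epf}{\hfill$\square$\medskip}

\begin{document}
\title{Stability, instability and bifurcation of Rayleigh--B\'enard solutions of the Boltzmann equation}
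\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a hard-sphere gas under gravity between two diffusely reflecting walls, at small Knudsen number, in two and three dimensions. For any gravity and any Rayleigh number, every nondegenerate stationary solution of the Oberbeck--Boussinesq equations has a kinetic counterpart. The counterpart is exponentially stable if the fluid solution is linearly stable, and nonlinearly unstable if the fluid solution is linearly unstable. Perturbations need no preparation, and initial data may be large, provided the corresponding fluid solution is regular and attracted to the stationary one. We also prove that the Boltzmann equation has its own critical Rayleigh number, at which rolls bifurcate with exchange of stability.
\end{abstract}

\section{Introduction}

The subject of this paper is the B\'enard problem for a gas at small Knudsen number $\e$. We ask how much of the stability theory of the Oberbeck--Boussinesq (O-B) equations is inherited by the Boltzmann equation.

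The laminar kinetic solution was constructed by Esposito, Marra and Lebowitz \cite{EML}, and its stability was proved by Arkeryd, Esposito, Marra and Nouri \cite{AEMN1}. In \cite{AEMN2}, our starting point, the latter authors constructed a roll solution and proved its stability; an exponential rate was added in \cite{AEMN3}. The theorem of \cite{AEMN2} requires small gravity, a Rayleigh number close to the first critical value, and small two-dimensional perturbations which agree with an asymptotic expansion up to $O(\e^5)$. In general domains, estimates uniform in $\e$ were obtained in \cite{EGKM,GJZ} for small data with bounded initial time derivative. Like the recent study of Couette flow \cite{CZ}, these works concern a regime of small forcing, in which no instability occurs. We remove the restrictions of \cite{AEMN2} just listed, and we also treat unstable solutions and the bifurcation point.

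Let $\bx=(x,y,z)\in\Omega=\T^2\times(0,1)$, with arbitrary horizontal periods, let $v\in\R^3$, and let $n$ be the outer normal. The problem is
\begin{equation}\label{BE}
\begin{aligned}
&\partial_tF+\e^{-1}v\cdot\nabla F-G\partial_{v_z}F=\e^{-2}Q(F,F),\\
&F=\frac{e^{-|v|^2/2\Theta}}{2\pi\Theta^2}\int_{n\cdot v'>0}F(v')\,n\cdot v'\,dv'\qquad\text{on }\gamma_-=\{\bx\in\partial\Omega,\ n\cdot v<0\}.
\end{aligned}
\end{equation}
Here $Q$ is the symmetrized hard-sphere collision operator. The wall temperature is $\Theta=1$ at $z=0$ and $\Theta=1-\e\lambda$ at $z=1$. Let $M$ be the standard Maxwellian and let $m(z)$ be the multiple of $e^{-\e Gz}$ with mean one. We write
\[
F=mM(1+\e f).
\]
The total mass of $F$ is always $|\Omega|$, so that $f$ has \emph{zero mass}: $\iint f\,mM\,d\bx\,dv=0$.

The limit system is
\begin{equation}\label{OB}
\begin{aligned}
&\partial_tu+u\cdot\nabla u+\nabla p=\hat\eta\Delta u+G\theta e_z,\qquad \dv u=0,\\
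&\partial_t(\tfrac52\theta-\theta_\Omega)+\tfrac52u\cdot\nabla\theta+Gu_z=\hat\kappa\Delta\theta,\\
&u|_{\partial\Omega}=0,\qquad\theta|_{z=0}=0,\qquad\theta|_{z=1}=-\lambda .
\end{aligned}
\end{equation}
The coefficients $\hat\eta,\hat\kappa>0$ are defined in Section 2, and $\theta_\Omega$ is the mean of $\theta$. This nonlocal term comes from mass conservation. It was found for the Navier--Stokes--Fourier system in \cite{BFO}, and it does not affect stationary solutions. The laminar solution is $U_\lambda=(0,-\lambda z)$, and the Rayleigh number is $Ra=G(\frac52\lambda-G)/\hat\eta\hat\kappa$. We identify $(u,\theta)$ with
\[
\rho+u\cdot v+\theta\,\frac{|v|^2-3}2,\qquad\rho=\theta_\Omega-\theta .
\]
These functions, with $\dv u=0$ and $u_z|_{\partial\Omega}=0$, form a closed subspace $\cH$ of $L^2(M\,d\bx\,dv)$. The norm of this $L^2$ space is denoted by $\|\cdot\|_0$, and the orthogonal projection on $\cH$ by $\cP$.

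Let $U$ be a stationary solution of (\ref{OB}); it is smooth. Write the linearized equations as $\partial_tW=\cA W$ in $\cH$. For $a\in\R^2$ put $\tau_af=f(\bx-(a,0),v)$. Translation invariance puts the functions $a\cdot\nabla U$ in the kernel of $\cA$. We call $U$
\begin{itemize}\setlength{\itemsep}{0pt}
\item \emph{nondegenerate} if these functions exhaust the generalized kernel of $\cA$;
\item \emph{stable} if moreover all nonzero eigenvalues have negative real part;
\item \emph{unstable} if some eigenvalue has positive real part.
\end{itemize}
Let $|f|_y$ be the $H^1$ norm in the variable $y$ alone, let $\omega=(1+|v|^2)^2M^{1/2}$, and set
\[
\|f\|^2=\iiint|f|_y^2\,M\,dx\,dz\,dv,\qquad\|f\|_\infty=\operatorname*{ess\,sup}_{x,z,v}\ \omega|f|_y,\qquad N(f)=\|f\|+\e\|f\|_\infty .
\]
A solution $V(t)$ of (\ref{OB}) is \emph{regular} if it is smooth for $t>0$, continuous in $\|\cdot\|$ for $t\ge0$, and belongs to $L^4((0,T);L^4_{x,z}H^1_y)$ for every $T$.

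\begin{theorem}\label{main}
Let $G>0$ and $\lambda\in\R$ be arbitrary, and let $U$ be a nondegenerate stationary solution of (\ref{OB}). There are $\e_0,\delta,\sigma,C>0$ such that the following holds for $\e\le\e_0$.
\begin{enumerate}
\item[(i)] Problem (\ref{BE}) has a nonnegative solution of the form $f=\tau_{ct}f_s$, $c\in\R^2$, with
\[
\|f_s-U\|_0+|c|\le C\e,\qquad\|f_s-U\|_\infty\le C\e^{1/2}.
\]
Up to translations, $f_s$ is the only such profile with $\|f_s-U\|_\infty+|c|\le\delta$. If $U$ is invariant under a half turn about a vertical axis, then $c=0$ and the solution is stationary.
\item[(ii)] Let $U$ be stable and $N(f_0-f_s)\le\delta$. Then the solution with datum $f_0$ is global, and for some $a$ with $|a|\le CN(f_0-f_s)$,
\[
N\big(f(t)-\tau_{a+ct}f_s\big)\le Ce^{-\sigma t}N(f_0-f_s),\qquad t\ge0 .
\]
\item[(iii)] Let $U$ be stable. Let $f_0^\e$ be data of any size with $\|f_0^\e-f_0\|+\e\|f_0^\e\|_\infty\to0$. Suppose that $\cP f_0$ generates a regular solution of (\ref{OB}) which tends in $\|\cdot\|$ to a translate of $U$. Then, for all sufficiently small $\e$, the solution with datum $f_0^\e$ is global and converges exponentially, in the norm $N$, to a translate of $\tau_{ct}f_s$.
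\item[(iv)] Let $U$ be unstable. Then there are data with $F_0\ge0$ and $N(f_0-f_s)$ arbitrarily small, whose solutions satisfy $\inf_aN(f(t)-\tau_af_s)\ge\delta$ at some time.
\end{enumerate}
In all cases $F_0\ge0$ implies $F(t)\ge0$.
\end{theorem}

Nondegeneracy fails at the onset of convection, which is the object of the second theorem. Let $\lambda_c$ be the least $\lambda>2G/5$ for which the linearization at $U_\lambda$ has a nontrivial kernel. We assume that this kernel has dimension two. This is the classical situation of one critical pair of wave vectors \cite{Iu}, and it includes the setting of \cite{AEMN2}.

\begin{theorem}\label{onset}
Let $G>0$ be arbitrary. There are $\delta_0,\delta_1,\e_0>0$ and numbers $\lambda_\e=\lambda_c+O(\e)$ such that, for $\e\le\e_0$ and $|\lambda-\lambda_c|\le\delta_0$, the stationary solutions of (\ref{BE}) with $\|f-U_{\lambda_c}\|_\infty\le\delta_1$ are exactly the following. All of them are nonnegative.
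\begin{enumerate}
\item[(a)] A laminar solution $U_\lambda+O(\e)$, independent of $(x,y)$. It is stable as in (ii) for $\lambda<\lambda_\e$, and unstable as in (iv) for $\lambda>\lambda_\e$.
\item[(b)] For $\lambda>\lambda_\e$, the translates of a roll solution $U_\lambda+\alpha e^++O(\alpha^2+\e)$, where $e^+$ is a critical eigenfunction and $\alpha$ is comparable to $(\lambda-\lambda_\e)^{1/2}$. It is stable as in (ii).
\end{enumerate}
The errors are measured in $\|\cdot\|_0$. The constants in (ii) and (iv) depend on $\e$ and $\lambda$ only through $|\lambda-\lambda_\e|$, and the decay rate can be taken comparable to $|\lambda-\lambda_\e|$.
\end{theorem}

Both theorems hold, with the same proofs, in the class of functions independent of $y$. The spectral hypotheses then concern only that class, and $N$ contains no derivative. In this case every datum in $\cH$ generates a regular solution, by the usual two-dimensional theory (cf.\ \cite{FMT}), so (iii) covers the whole hydrodynamic basin of attraction of $U$. The perturbation in (ii) may contain sound waves and nonhydrodynamic components, and it may change $F$ pointwise by an amount independent of $\e$. The rate $\e$ in (i) is optimal for $\lambda\ne0$. We make no claim about stability in the marginal cases, namely $\lambda=\lambda_\e$, or eigenvalues at $\pm i\tau\neq0$ and none to their right.

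Our method is to prove that the resolvent of the linearized kinetic operator converges to that of $\cA$, uniformly on half planes away from the eigenvalues. The basic tool is an estimate of the hydrodynamic part of the solution in $H^1$, up to the frequency $1/\e$, which involves no time derivative. It gives compactness, and it controls the nonlinearity at the level of the energy.

Several ingredients come from earlier work. At bounded frequencies we argue by duality, as in \cite{Ma,AEMN2}, though our dual problem is the fluid one. At high frequencies we use the damping of sound by the walls, discovered in \cite{DGLM} and studied for the Boltzmann equation in \cite{JM}. The pointwise bound follows Guo's $L^2$--$L^\infty$ scheme \cite{Guo}; for related treatments of the walls see \cite{GJZ,CZ}. Large data are handled by subtracting the fluid solution and an initial layer, as in \cite{GT} in the absence of walls. Positivity through the negative part is an idea of Arkeryd and Nouri, who also studied a kinetic Taylor--Couette bifurcation \cite{AN}. Exchange of stability follows \cite{CR}; see \cite{HKNT} for a related singular limit in fluid mechanics.

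Section 2 contains the linear theory and the construction of $f_s$. The approximate solution and the initial layer are described in Section 3. The proof of Theorem \ref{main} is completed in Section 4, and Theorem \ref{onset} is proved in Section 5.

\section{Stationary case}

We develop the linear theory for the stationary and the time-dependent problem together. Constants implicit in $\lesssim$ and $\simeq$ do not depend on $\e$.

Put $\av g=\int gM\,dv$, $J(f,g)=M^{-1}Q(Mf,Mg)$ and $L=2J(1,\cdot)=-\nu+\mathcal K$. Let $P$ be the orthogonal projection on $\ker L=\operatorname{span}\{1,v,|v|^2\}$, and let $f^\perp=f-Pf$. We use the following classical facts \cite{CIP,Gl,Guo}. The operator $L$ is symmetric, $\nu\simeq1+|v|$, $PJ=0$, and
\begin{equation}\label{coll}
-\av{\bar fLf}\gtrsim\av{\nu|f^\perp|^2},\qquad J(f,g)=-\tfrac12L(fg)\quad\text{for }f,g\in\ker L .
\end{equation}
The kernel $k$ of $\omega\mathcal K\omega^{-1}$, and that of its gain part, satisfy
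\begin{equation}\label{kernel}
|k(v,v')|\lesssim|v-v'|^{-1}e^{-c_0|v-v'|^2},\qquad\int|k(v,v')|\,dv'\lesssim\nu(v)^{-1}.
\end{equation}
The gain and loss parts of $J$ each obey $\av{\nu^{-1}|J(f,g)|^2}\lesssim\av{\nu|f|^2}\av{\nu|g|^2}$ and $\omega|J(f,g)|\lesssim\nu\sup\omega|f|\sup\omega|g|$. Let $\|f\|_4$ be the $L^4(dx\,dz)$ norm of $\av{\nu|f|_y^2}^{1/2}$. Since $H^1(\T)$ is an algebra,
\begin{equation}\label{J}
\|\nu^{-1/2}J(f,g)\|\lesssim\min\big(\|f\|_4\|g\|_4,\ \|f\|_\infty\|\nu^{1/2}g\|\big),\qquad\|\nu^{-1}J(f,g)\|_\infty\lesssim\|f\|_\infty\|g\|_\infty .
\end{equation}
Set $A=v\otimes v-|v|^2I/3$, $B=v(|v|^2-5)/2$, $\hat A=-L^{-1}A$ and $\hat B=-L^{-1}B$. The transport coefficients are given by
\[
\av{\hat A_{ij}A_{kl}}=\hat\eta\big(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac23\delta_{ij}\delta_{kl}\big),\qquad\av{\hat B_iB_j}=\hat\kappa\delta_{ij}.
\]
The functions $M^{1/2}\hat A$ and $M^{1/2}\hat B$ decay faster than any power of $|v|$. So do their gradients, as one sees by differentiating $\nu\hat A=A+\mathcal K\hat A$ and using the explicit kernel.

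In a frame moving with horizontal velocity $c$, $|c|\le1$, put $D=(\e^{-1}v-c)\cdot\nabla-G\partial_{v_z}$. Since $D(mM)=0$, problem (\ref{BE}) becomes
\begin{equation}\label{feq}
\partial_tf+Df=\e^{-2}mLf+\e^{-1}mJ(f,f),\qquad f=(1+\e b)P_\gamma f+b\quad\text{on }\gamma_- .
\end{equation}
Here $P_\gamma f=\sqrt{2\pi}\int_{n\cdot v>0}f\,M\,n\cdot v\,dv$ and $1+\e b=\Theta^{-2}e^{|v|^2(1-1/\Theta)/2}$. The function $b$ has zero incoming flux, $\int_{n\cdot v<0}bMv_z\,dv=0$. Moreover $b=\theta(|v|^2-4)/2+O(\e)$ in $\|\cdot\|_\infty$, where $\theta$ has the wall values (\ref{OB}).

The operator $D$ is skew for the product $(f,g)=\iint f\bar g\,mM$, and we use this product in Green's formula. As $m=1+O(\e)$, it defines a norm equivalent to $\|\cdot\|_0$. Let $\|f\|_\gamma^2$ be the integral of $|f|_y^2|v_z|M$ over both walls and all velocities for which $f$ is defined.

The linear problem is
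\begin{equation}\label{lin}
(s+\cL_q)f=S=g+\e^{-1}h,\qquad f=(1+\e b)P_\gamma f+r\quad\text{on }\gamma_-,
\end{equation}
where $\cL_q=D-\e^{-2}mL-2\e^{-1}mJ(q,\cdot)$. Throughout, $Ph=0$, $r$ has zero incoming flux, and $f$ and $g$ have zero mass. In particular $\av{v_zf}=0$ on the walls. We assume $\|q\|_\infty\le K$ and $\re s\ge-K$ for a fixed, arbitrary $K$, and we take $\e$ small in terms of $K$. Functions may be complex valued. Solutions are those for which $\|\nu^{1/2}f\|$, $\|\nu^{-1/2}Df\|$ and $\|f\|_\gamma$ are finite; Green's formula holds for them \cite{BP}. The \emph{time-dependent problem} is (\ref{lin}) with $\partial_t$ in place of $s$. The data are measured by
\[
\cD=\|g\|+\|\nu^{-1/2}h\|+\e^{-1/2}\|r\|_\gamma .
\]

Extend $f$ by the reflection $(z,v_z)\mapsto(-z,-v_z)$ to a function of period $2$ in $z$. Let $\xi$ be the Fourier variable of $\bx$, and let $\Lambda$ be the multiplier $\min(|\xi|,\e^{-1})$. Define
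\[
\tn f^2=\|f\|^2+\|\Lambda Pf\|^2+\e^{-2}\|\nu^{1/2}f^\perp\|^2+\e^{-1}\|f-P_\gamma f\|_\gamma^2 .
\]
Separating high and low frequencies gives, for each $\eta>0$ and $\e\le\e(\eta)$,
\begin{equation}\label{interp}
\|\nu^{1/2}f\|\le\eta\tn f+C_\eta\|f\|_0 .
\end{equation}
Likewise, if $\e\to0$ and $\tn f$ stays bounded, a subsequence converges in $\|\cdot\|_0$ to an element of $H^1(\Omega;\ker L)$.

\begin{lemma}\label{gard}
Solutions of (\ref{lin}) satisfy $\tn f\lesssim\|f\|_0+\cD$. For the time-dependent problem, uniformly in $T$,
\[
\sup_{[0,T]}\|f\|^2+\int_0^T\tn f^2dt\lesssim\|f(0)\|^2+\int_0^T\big(\|f\|_0^2+\cD^2\big)dt .
\]
\end{lemma}

\pf{Lemma \ref{gard}}
By (\ref{J}) and (\ref{interp}) we may include $2mJ(q,f)$ in $h$, and it is enough to prove the bounds with $\|f\|$ in place of $\|f\|_0$. So let $q=0$; then $\partial_y$ commutes with the problem.

On $\gamma_-$ the function $f-P_\gamma f=\e bP_\gamma f+r$ is orthogonal to the constants. Hence Green's formula and (\ref{coll}) give
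\begin{equation}\label{energy}
(\re s)_+\|f\|^2+\e^{-1}\|f-P_\gamma f\|_\gamma^2+\e^{-2}\|\nu^{1/2}f^\perp\|^2\lesssim\|f\|^2+\cD^2+\e\|P_\gamma f\|_\gamma^2 .
\end{equation}
Next multiply the equation by $\e(2z-1)v_z(1+|v|^2)^{-1/2}\bar f$. The boundary term is a positive multiple of the integral of $v_z^2(1+|v|^2)^{-1/2}|f|^2mM$, so
\begin{equation}\label{trace}
\|P_\gamma f\|_\gamma^2\lesssim(1+\e|\re s|)\|f\|^2+\|f-P_\gamma f\|_\gamma^2+\e^{-2}\|\nu^{1/2}f^\perp\|^2+\cD^2 .
\end{equation}
Thus the last term of (\ref{energy}) can be dropped.

It remains to bound $\Lambda Pf$. The extended function satisfies
\[
(\e s-\e c\cdot\nabla+v\cdot\nabla)f=Z+\sum_{j=0,1}\delta(z-j)\,v_z[f]_j ,
\]
where $Z$ is the extension of $\e G\partial_{v_z}f+\e^{-1}mLf+\e g+h$ and $[f]_j$ is the jump at $z=j$. Since $P_\gamma f$ does not depend on $v$, $\|[f]_j\|_\gamma\lesssim\|f-P_\gamma f\|_\gamma$.

A product of nonzero polynomials is nonzero. By compactness, the norm of $(s'+iv\cdot\xi)\phi$ is therefore comparable to $(|s'|+|\xi|)\av{|\phi|^2}^{1/2}$ for $\phi\in\ker L$. We take $s'=\e s-i\e c\cdot\xi$ and test the Fourier transformed equation with a basis $\{p\}$ of the polynomials of degree at most three. With $d=|\e s|+|\xi|$, this gives
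\begin{equation}\label{symbol}
d\,\av{|P\hat f|^2}^{1/2}\lesssim d\,\av{|\hat f^\perp|^2}^{1/2}+\sum_p|\av{\hat Zp}|+\sum_{p,j}|\av{v_z[\hat f]_jp}| .
\end{equation}
Multiply by $\Lambda/d\le1$, square, and sum over $\xi\ne0$. The last term does not depend on $\xi_z$, and $\sum_{\xi_z}\Lambda^2/d^2\lesssim\e^{-1}$. Therefore
\[
\|\Lambda Pf\|^2\lesssim\e^{-2}\|\nu^{1/2}f^\perp\|^2+\e^{-1}\|f-P_\gamma f\|_\gamma^2+\|f\|^2+\cD^2 .
\]

In the time-dependent case, (\ref{energy}) and (\ref{trace}) are integrated in time; the term $\e|\re s|\|f\|^2$ becomes $\e(\|f(0)\|^2+\|f(T)\|^2)$. We apply (\ref{symbol}), with $s=i\tau$, to the space-time transform of $1_{[0,T]}f$. Its right side then also contains $\e$ times moments of $\hat f(0,\xi)$ and $\hat f(T,\xi)$. These contribute $O(\|f(0)\|^2+\|f(T)\|^2)$, because $\int_\R\e^2\Lambda^2d^{-2}d\tau=2\e\Lambda^2/|\xi|\le2$.
\epf

Let $\|f\|_{\rm loc}$ be the supremum of the norms $\|\cdot\|$ of the restrictions of $f$ to squares of side $\e$ in the $(x,z)$ plane.

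\begin{lemma}\label{emb}
For every $f$,
\begin{align}
&\|f\|_4^2\lesssim N(f)\tn f,&&\|f\|_4^4\lesssim\|f\|^2(\|f\|+\|\partial_xf\|)\tn f+\e^2\|f\|_\infty^2\tn f^2,\label{L4}\\
&\|f\|_{\rm loc}\lesssim\e(\tn f+\tn{\partial_xf}),&&\|f\|_{\rm loc}\lesssim\e^{1/2}(\|f\|+\|\partial_xf\|).\label{loc}
\end{align}
\end{lemma}

\pf{Lemma \ref{emb}}
Let $f^\flat$ be the extension of $Pf$, mollified in $(x,z)$ at scale $\e$. Then
\[
\|\nabla_{x,z}f^\flat\|+\e^{-1}\|\nu^{1/2}(f-f^\flat)\|\lesssim\tn f,\qquad\|f^\flat\|_\infty\lesssim\|f\|_\infty .
\]
It follows that $\|f-f^\flat\|_4^2\lesssim\e\|f\|_\infty\tn f$. Ladyzhenskaya's inequality gives
\[
\|f^\flat\|_4^4\lesssim\|f\|^2(\|f\|+\|\partial_xf^\flat\|)(\|f\|+\|\partial_zf^\flat\|),
\]
and (\ref{L4}) follows. For (\ref{loc}), use the embedding $H^1\subset L^\infty$ in one variable: successively in $x$ and $z$ for $f^\flat$ to get the first bound, and in $x$ for $f$ to get the second.
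\epf

\begin{lemma}\label{sup}
Solutions of (\ref{lin}) with $\|f\|_\infty<\infty$ satisfy
\[
\|f\|_\infty\lesssim\e^{-1}\|f\|_{\rm loc}+\e^2\|\nu^{-1}S\|_\infty+\|r\|_\infty .
\]
For the time-dependent problem the same holds with suprema in time, after adding $\|f(0)\|_\infty$ on the right. A weight $e^{\sigma t}$, $|\sigma|\le K$, may be inserted in all suprema.
\end{lemma}

\pf{Lemma \ref{sup}}
The stationary case is obtained by omitting $t$ in what follows. Measure lengths in units of $\e$ and times in units of $\e^2$. The slab then has height $1/\e$ and the force is $\e^2G$. The damping coefficient in the equation for $\omega f$ is at least $\nu/2$, since the force, the weight and $s$ lower it by at most $C\e^2\nu$.

Put $H=\omega|f|_y$, $H^*=\sup H$, $H_w=\sup|P_\gamma f|_y$, $X=(x,z)$ and $kH=\int|k|H\,dv'$. Let
\[
E=\|f(0)\|_\infty+\sup\big(\e^2\|\nu^{-1}S\|_\infty+\|r\|_\infty\big)+\e H^* ,
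\]
where the last term accounts for $J(q,f)$. Translations in $y$ preserve $|\cdot|_y$. So integration along the backward characteristic $(X_\tau,V_\tau)$, up to the time $\tau_b$ at which it meets a wall or $t=0$, gives
\begin{equation}\label{duh}
H(t,X,v)\lesssim E+e^{-c_0\tau_b}H_w+I(t,X,v),\qquad I=\int_0^{\tau_b}e^{-c_0\tau}(kH)(t-\tau,X_\tau,V_\tau)\,d\tau .
\end{equation}
The term with $H_w$ is present only if a wall is met. By (\ref{kernel}), for each $\eta>0$,
\begin{equation}\label{trunc}
kH\le\eta H^*+C_\eta\int_{|v'|\le C_\eta}H\,dv' .
\end{equation}

Fix a radius $\varrho$. In $\int_{|v|\le\varrho}I\,dv$, very small and very large $\tau$ contribute a small multiple of $H^*$. For the remaining $\tau$ use (\ref{trunc}) and the affine change of variables $(v_x,v_z)\mapsto X_\tau$, whose Jacobian is $\tau^2$. The Cauchy--Schwarz inequality then yields, for every $\eta>0$,
\begin{equation}\label{avg}
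\int_{|v|\le\varrho}I\,dv\le\eta H^*+C_{\eta,\varrho}\,\e^{-1}\sup\|f\|_{\rm loc} .
\end{equation}

At a wall, the outgoing velocities with $|v|>\varrho$ or $|v_z|<1/\varrho$ contribute at most $\eta H^*$ to $H_w$, if $\varrho$ is large. For the other outgoing velocities, the backward characteristic meets no wall before a time of order $1/(\varrho\e)$. Hence (\ref{duh}) and (\ref{avg}) give, for every $\eta>0$ and small $\e$,
\begin{equation}\label{wall}
H_w\le\eta H^*+C_\eta\big(E+\e^{-1}\sup\|f\|_{\rm loc}\big).
\end{equation}

Finally, $H^*\lesssim E+H_w+\sup kH$ by (\ref{duh}). Fix $\eta$ in (\ref{trunc}) so small that its first term can be absorbed. Bound the velocity integral in (\ref{trunc}) by (\ref{duh}), and then use (\ref{avg}) and (\ref{wall}) with a much smaller $\eta$. For small $\e$ all multiples of $H^*$ are absorbed.
\epf

\noindent{\bf Solvability for fixed $\e$.} If $L$ is replaced by $-\nu$, $q=0$, and the incoming data are prescribed, the problem is solved along characteristics. Now restore $\mathcal K$, $J(q,\cdot)$, the reflection operator and any bounded term of finite rank, all multiplied by a common factor in $[0,1]$. Let $s\ge s_0(\e)$ be real. In Green's formula, $s\|f\|^2$ absorbs the bounded terms, $\e^{-2}\|\nu^{1/2}f\|^2$ absorbs $J(q,f)$, and the boundary term is controlled by the multiplier used for (\ref{trace}). These bounds and Lemma \ref{sup} are uniform in the factor. The method of continuity therefore gives a unique solution, which is bounded in $\|\cdot\|_\infty$ if $\nu^{-1}S$ and $r$ are. It has zero mass when the data have zero mass and flux.

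The same argument, applied to $e^{-st}f$, solves the time-dependent problem. It uses only the smallness of $\e\|q\|_\infty$. In particular, solutions of (\ref{feq}) are unique as long as $\e\|f\|_\infty$ is small, and these are the only solutions we consider.

\medskip
We now compare (\ref{lin}) with the fluid problem. Let $U=(u,\theta)\in\cH$ be smooth, with $u=0$ on the walls; it need not solve (\ref{OB}). For $W=(w,\vartheta)$ and real $\Phi=(\varphi,\psi)$ in $\cH\cap H^1_0$, the operator $\cA$ is given by
\begin{equation}\label{form}
\begin{aligned}
(-\cA W,\Phi)_\cH=\int_\Omega\Big[&\hat\eta\nabla w:\nabla\varphi+\hat\kappa\nabla\vartheta\cdot\nabla\psi-G\vartheta\varphi_z+Gw_z\psi\\
&-(u\otimes w+w\otimes u):\nabla\varphi-\tfrac52(u\vartheta+w\theta)\cdot\nabla\psi\Big].
\end{aligned}
\end{equation}
It is a lower order perturbation of a negative self-adjoint operator with compact resolvent. Thus it has finitely many eigenvalues in each half plane $\re s\ge-K$. Both $\cA$ and $\cA^*$ have domain $\cH\cap H^1_0\cap H^2$. Put
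\[
\mu=\e^{1/2}+|c|+\|q-U\|_\infty .
\]

\begin{lemma}\label{dual}
For $s$ in a bounded set and $\Phi$ in the domain of $\cA^*$, solutions of (\ref{lin}) satisfy $\|f-\cP f\|_0\lesssim\e(\tn f+\|g\|)$ and
\[
\big|(\cP f,(\bar s-\cA^*)\Phi)_\cH-(\cP g,\Phi)_\cH\big|\lesssim\big(\|\nu^{-1/2}h\|+\e\|g\|+\mu\tn f\big)\|\Phi\|_{H^2}.
\]
\end{lemma}

\pf{Lemma \ref{dual}}
Write $Pf=\rho+w\cdot v+\vartheta(|v|^2-3)/2$ and $E=\e(\tn f+\|g\|)$. The mass balance and the zero flux at the walls give $|\int w\cdot\nabla\chi|\lesssim E\|\chi\|_{H^1}$ for all $\chi\in H^1(\Omega)$. So the gradient part of $w$ is $O(E)$ in $L^2$. The momentum balance gives $\nabla(\rho+\vartheta)=-\dv\av{Af^\perp}+O(E)=O(E)$ in $H^{-1}$. By Ne\v cas' inequality, $\rho+\vartheta$ differs from its mean by $O(E)$ in $L^2$. Zero mass gives $\int\rho=O(E)$. This proves the first bound.

For the second we may take $\Phi=(\varphi,\psi)$ real. As a function of $v$, it satisfies $v\cdot\nabla\Phi=A:\nabla\varphi+B\cdot\nabla\psi$. Test (\ref{lin}) with
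\[
\Psi=\Phi+\e\Psi_1,\qquad\Psi_1=m^{-1}(\hat A:\nabla\varphi+\hat B\cdot\nabla\psi).
\]
The terms of order $\e^{-1}$ in the interior cancel, since $mL\Psi_1=-v\cdot\nabla\Phi$. On the walls $\Phi$ is constant and $\av{v_zf}=\av{v_z\Psi_1}=0$. We obtain
\begin{equation}\label{weak}
\begin{aligned}
s(f,\Psi)&+\big(f,\ G(\varphi_z+\psi v_z)-v\cdot\nabla\Psi_1+c\cdot\nabla\Psi+\e G\partial_{v_z}\Psi_1\big)-2(mJ(q,f),\Psi_1)\\
&+\int_{\partial\Omega}m\av{(f-P_\gamma f)\Psi_1\,v\cdot n}=(g,\Psi)+(h,\Psi_1).
\end{aligned}
\end{equation}
By the trace theorem, the boundary term is $O(\e^{1/2}\tn f\|\Phi\|_{H^2})$. Within the stated error we may replace $f,q,m,\Psi$ by $W=\cP f,U,1,\Phi$, and drop the terms containing $c$, $\e G$ and $h$. Writing now $W=(w,\vartheta)$, we have by (\ref{coll})
\begin{align*}
-\av{W\,v\cdot\nabla\Psi_1}&=-\hat\eta\,w\cdot\Delta\varphi-\hat\kappa\,\vartheta\Delta\psi,\\
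-2\av{J(U,W)\Psi_1}&=-\av{UW\,v\cdot\nabla\Phi}=-(u\otimes w+w\otimes u):\nabla\varphi-\tfrac52(u\vartheta+w\theta)\cdot\nabla\psi,\\
\av{W(\varphi_z+\psi v_z)}&=(\vartheta_\Omega-\vartheta)\varphi_z+w_z\psi .
\end{align*}
Since $\int\varphi_z=0$, these terms add up to $(W,-\cA^*\Phi)_\cH$.
\epf

The next lemma excludes sound waves. It is the reason why no smallness of $G$ or $U$ is needed.

\begin{lemma}\label{high}
For every $\eta>0$, solutions of (\ref{lin}) satisfy $\|f\|_0\le\eta(\tn f+\cD)$ if $|s|$ is large enough and $\e$ is small enough, the two conditions being independent of each other.
\end{lemma}

\pf{Lemma \ref{high}}
As before we may take $q=0$. If the claim fails, there are solutions with $\e\to0$, $|s|\to\infty$, $\tn f+\cD\le1$ and $\|f\|_0\ge\eta$. A subsequence converges in $\|\cdot\|_0$ to some $f_\infty=\rho+w\cdot v+\vartheta(|v|^2-3)/2\ne0$ in $H^1$, with $\int\rho=0$. If $|\e s|\to\infty$, then (\ref{symbol}) gives $f_\infty=0$. So we may assume $\e s\to s_*\in\mathbb C$. The conservation laws then give
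\[
s_*\rho+\dv w=0,\qquad s_*w+\nabla(\rho+\vartheta)=0,\qquad s_*\vartheta+\tfrac23\dv w=0 .
\]

To find the boundary values, multiply (\ref{lin}) by $\e\chi(\bx)p(v)$, where $\chi\in C^\infty(\bar\Omega)$ and $p$ is a polynomial with $\av{v_zp}=0$. The boundary term involves only $f-P_\gamma f$, so it tends to zero. In the limit $|\int\av{f_\infty pv}\cdot\nabla\chi|\lesssim\|\chi\|_{L^2}$, which forces $\av{f_\infty v_zp}=0$ on the walls. The choices $p=1,\ v_xv_z,\ v_yv_z,\ B_z$ give $w=0$ and $\vartheta=0$ there.

If $s_*\ne0$, then $\rho=\frac32\vartheta$, $s_*w=-\frac52\nabla\vartheta$ and $s_*^2\vartheta=\frac53\Delta\vartheta$. Each horizontal Fourier coefficient of $\vartheta$ solves a linear second order equation in $z$ with zero Cauchy data. Hence $f_\infty=0$.

If $s_*=0$, then $f_\infty\in\cH$. For fixed $\Phi$, (\ref{weak}) shows that $s(f,\Psi)$ stays bounded. So $f_\infty$ is orthogonal to a dense subset of $\cH$, and again $f_\infty=0$.
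\epf

Let $\Pi f=\sum_j(\cP f,e_j^*)_\cH\,e_j$ be a finite sum, possibly empty. We assume that $e_j,e_j^*\in\cH$ are smooth and that the $e_j$ have zero horizontal mean.

\begin{proposition}\label{res}
Let $\Sigma\subset\{\re s\ge-K\}$ be closed and disjoint from the spectrum of $\cA-\Pi$. If $\mu$ is small enough and $s\in\Sigma$, then problem (\ref{lin}) with $\cL_q+\Pi$ in place of $\cL_q$ has a unique solution, and
\begin{equation}\label{resb}
\tn f\lesssim\cD .
\end{equation}
The solution is bounded in $\|\cdot\|_\infty$ if $\nu^{-1}S$ and $r$ are. On bounded subsets of $\Sigma$,
\begin{equation}\label{conv}
\|f-(s-\cA+\Pi)^{-1}\cP g\|_0\lesssim\|\nu^{-1/2}h\|+\e\|g\|+\mu\tn f .
\end{equation}
For each $\eta>0$ we have $\|f\|\le\eta\cD$ when $|s|$ is large and $\e$ is small. The constants are uniform under small $C^1$ changes of $U$. Solvability and (\ref{resb}) persist under perturbations of $\Pi$ that have zero mass and small operator norm in $\|\cdot\|$.
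\end{proposition}

\pf{Proposition \ref{res}}
Apply the preceding lemmas with $g-\Pi f$ in place of $g$. For large $|s|$, Lemmas \ref{gard} and \ref{high} give (\ref{resb}). With (\ref{interp}) they also give $\|f\|\le\eta\cD$.

For bounded $s$, put $W=\cP f-(s-\cA+\Pi)^{-1}\cP g$ and solve $(\bar s-\cA^*+\Pi^*)\Phi=W$. Then $\|\Phi\|_{H^2}\lesssim\|W\|_0$, and Lemma \ref{dual} gives (\ref{conv}). Thus $\|f\|_0\lesssim\cD+\mu\tn f$, and Lemma \ref{gard} gives (\ref{resb}) for small $\mu$.

For existence, enlarge $\Sigma$ to a half plane with small disjoint discs around the eigenvalues removed. This set is connected and contains the large real $s$, for which solvability is known. We conclude by the method of continuity in $s$, using Lemma \ref{sup} for bounded solutions. The last assertion follows from a Neumann series.
\epf

\begin{lemma}\label{pos}
Let $f$ be a real solution of (\ref{feq}) with $\sup\e\|f\|_\infty$ small enough. If $f$ is independent of $t$, or if $F(0)\ge0$, then $F\ge0$.
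\end{lemma}

\pf{Lemma \ref{pos}}
Let $\eta=\sup\e\|f\|_\infty$ and $p=1+\e f=p_+-p_-$. The function $p_-$ vanishes on $\gamma_-$, at the initial time if there is one, and for $|v|\le\varrho$, where $\varrho\to\infty$ as $\eta\to0$. The loss frequency of $F$ is at least $\nu/2$. The gain term satisfies $J^+(p,p)\ge-2J^+(1+\e|f|,p_-)$. By (\ref{kernel}) and the pointwise bound for $J^+$, along characteristics and in the time unit $\e^2$,
\[
(\omega p_-)'+\tfrac14\nu\,\omega p_-\le C\,1_{|v|>\varrho}\,(\nu^{-1}+\eta\nu)\sup\omega p_- .
\]
Hence $\sup\omega p_-\lesssim(\varrho^{-2}+\eta)\sup\omega p_-$. This supremum is finite, so it is zero.
\epf

\pf{Theorem \ref{main}(i)}
Let $\mathfrak a\subset\R^2$ be the orthogonal complement of $\{a:a\cdot\nabla U=0\}$. By nondegeneracy, the spectral projection on $\ker\cA$ has the form
\[
\Pi f=-\ell(f)\cdot\nabla U,\qquad\ell(f)\in\mathfrak a .
\]
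The components of $\ell$ are inner products with elements of $\ker\cA^*$. The spectrum of $\cA-\Pi$ is that of $\cA$ with $0$ replaced by $-1$. So Proposition \ref{res} applies at $s=0$.

Let $f^a=U+\e f_2$ be the approximate solution given by the explicit computation of Lemma \ref{exp} below, with errors $S^a$ and $r^a$. We look for $f_s=f^a+R$ and impose $c=\ell(R)$. Then $-c\cdot\nabla U=\Pi R$, and the equation for $R$ is
\begin{equation}\label{Req}
(\cL_{f^a}+\Pi)R=-S^a+\e\,c\cdot\nabla f_2+\e^{-1}mJ(R,R),
\end{equation}
with boundary datum $-r^a$. For horizontal derivatives $\partial^\beta$ and $j=1,2,3$, put
\[
Y_j(R)=\sum_{|\beta|\le j}\tn{\partial^\beta R}+\sum_{|\beta|<j}\|\partial^\beta R\|_\infty .
\]
Differentiating the linear problem, by difference quotients, produces only commutators of lower order. Induction on $|\beta|$ with (\ref{resb}), Lemma \ref{sup} and the first bound in (\ref{loc}) shows that the solution of $(\cL_{f^a}+\Pi)f=S$ satisfies
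\[
Y_j(f)\lesssim\sum_{|\beta|\le j}\cD(\partial^\beta g,\partial^\beta h,\partial^\beta r)+\sum_{|\beta|<j}\big(\e^2\|\nu^{-1}\partial^\beta S\|_\infty+\|\partial^\beta r\|_\infty\big).
\]
By (\ref{J}), the source $\e^{-1}mJ(R,R')$ contributes $O(Y_j(R)Y_j(R'))$ to the right side. The errors $S^a,r^a$ contribute $O(\e^{1/2})$.

Start from $R^0=0$. Define $R^{n+1}$ by (\ref{Req}), with $R^n$ on the right and with $c=\ell(R^n)$ on both sides. Then $Y_3(R^{n+1})\lesssim\e^{1/2}+Y_3(R^n)^2$, so $Y_3(R^n)\lesssim\e^{1/2}$ for all $n$. The equation for $R^{n+1}-R^n$ contains the extra source $\ell(R^n-R^{n-1})\cdot\nabla R^n$, which is controlled by $Y_2(R^n)$. Hence
\[
Y_1(R^{n+1}-R^n)\lesssim\e^{1/2}Y_1(R^n-R^{n-1}).
\]
The limit solves (\ref{Req}), and
\begin{equation}\label{Y3}
Y_3(R)\lesssim\e^{1/2}.
\end{equation}
In (\ref{Req}) we now have $\|g\|+\|\nu^{-1/2}h\|\lesssim\e$ and $\mu\lesssim\e^{1/2}$. So (\ref{conv}) improves the estimate to $\|R\|_0\lesssim\e$, and then $|c|\lesssim\e$. Nonnegativity follows from Lemma \ref{pos}.

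The construction commutes with the horizontal translations and half turns that preserve $U$. So $f_s$ has these symmetries. A half turn reverses the sign of $\ell$, and so it forces $c=0$.

For uniqueness, let $(f',c')$ be another solution with $\|f'-U\|_\infty+|c'|\le\delta$. The map $a\mapsto\ell(\tau_af'-f_s)$ on $\mathfrak a$ is $C^1$ close to $a\mapsto\ell(\tau_aU-U)$, whose differential at $0$ is the identity. After a small translation of $f'$ we may thus assume that $\ell(f'-f_s)$ is the component of $c'-c$ in $\mathfrak a$. Since $f_s$ is constant in the directions orthogonal to $\mathfrak a$,
\[
(\cL_{(f'+f_s)/2}+\Pi_\e)(f'-f_s)=0,\qquad\Pi_\e f:=-\ell(f)\cdot\nabla f_s ,
\]
with drift $c'$ and homogeneous boundary conditions. By (\ref{Y3}), $\Pi_\e-\Pi=O(\e^{1/2})$. Proposition \ref{res} gives $f'=f_s$.
\epf

\noindent{\bf Remark.} By (\ref{Y3}), $f_s^\perp=\e f_2^\perp+O(\e^{3/2})$. The heat flux $\av{Bf_2}=-\hat\kappa\nabla\theta+\frac52u\theta$ cannot vanish identically if $\lambda\ne0$, because $\theta=0$ at $z=0$. So the rate $\e$ in (i) cannot be improved.

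\section{Stability: the expansion}

Two terms of the Hilbert expansion suffice, and no Knudsen layer is needed. In this section $c=0$. For Section 5 we allow a smooth force $Z\in\cH$ of zero horizontal mean. This means that $\av{vZ}$ and $\frac12\av{(|v|^2-5)Z}$ are added to the right sides of the momentum and temperature equations in (\ref{OB}).

\begin{lemma}\label{exp}
Let $V=(u,\theta)$ be a solution of (\ref{OB}) with force $Z$, smooth on $[0,T]\times\bar\Omega$. There is a function $f^a=V+\e f_2$ of zero mass, with $f_2$ and its derivatives in $(t,\bx)$ bounded in $\|\cdot\|_\infty$, such that
\begin{align*}
&\partial_tf^a+Df^a-\e^{-2}mLf^a-\e^{-1}mJ(f^a,f^a)=Z+S^a,\qquad S^a=g^a+\e^{-1}h^a,\\
&f^a=(1+\e b)P_\gamma f^a+b+r^a\quad\text{on }\gamma_- .
\end{align*}
Here $g^a,h^a,r^a$ satisfy the constraints of (\ref{lin}), and $\|g^a\|_\infty+\|\nu^{-1}h^a\|_\infty+\|r^a\|_\infty\lesssim\e$. The same bound holds for their horizontal derivatives. If $V$ is stationary, so is $f^a$.
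\end{lemma}

\pf{Lemma \ref{exp}}
Set
\[
f_2=-\hat A:\nabla u-\hat B\cdot\nabla\theta+\tfrac12(V^2)^\perp+p+\tfrac13|u|^2+v\cdot\nabla\chi .
\]
Here $\Delta\chi=Gu_z-\partial_t\rho+\av Z$ with Neumann conditions; the right side has mean zero. The additive constant in $p$ is chosen to give $f^a$ zero mass. It is bounded because $\int m\rho=O(\e)$.

By (\ref{coll}), $Lf_2+J(V,V)=v\cdot\nabla V$. Moreover
\[
\av{vf_2}=\nabla\chi,\quad\av{v\otimes vf_2}=pI+u\otimes u-\hat\eta(\nabla u+\nabla u^T),\quad\av{Bf_2}=-\hat\kappa\nabla\theta+\tfrac52u\theta .
\]
Taking moments against $1$, $v$ and $(|v|^2-5)/2$, we see that the equation for $\chi$ and the forced system (\ref{OB}) say exactly that $P(\partial_tV+v\cdot\nabla f_2-G\partial_{v_z}V)=Z$. Hence $g^a=\e(\partial_tf_2-G\partial_{v_z}f_2)$ and
\[
h^a=\e(v\cdot\nabla f_2)^\perp+(1-m)v\cdot\nabla V-2\e mJ(V,f_2)-\e^2mJ(f_2,f_2).
\]
On the walls, $V-P_\gamma V=\theta(|v|^2-4)/2=b+O(\e)$, so $r^a=O(\e)$. Finally $\av{v_zf^a}=0$ on the walls, so $r^a$ has zero flux and $g^a$ has zero mass.
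\epf

The part of the initial datum orthogonal to $\cH$ generates an initial layer. Let $f_*$ satisfy $\iint f_*M=0$, $\cP f_*=0$ and $\|f_*\|_\infty+\|\partial_xf_*\|_\infty<\infty$. Let $f^L$ solve $(\partial_t+\cL_0)f^L=0$ with $r=0$. Its initial value is $f_*$, corrected by a constant of order $\e$ so as to have zero mass.

\begin{lemma}\label{layer}
For every $T$, as $\e\to0$,
\[
\int_0^T\big(\|f^L\|^2+\|f^L\|_4^4\big)dt+\sup_{[0,T]}\e\|f^L\|_\infty\to0 .
\]
\end{lemma}

\pf{Lemma \ref{layer}}
By Lemma \ref{gard} and Gronwall's inequality, $\|f^L\|+\|\partial_xf^L\|\lesssim e^{Ct}$ and $\int_0^T\tn{f^L}^2\lesssim1$. Lemma \ref{sup} and the second bound in (\ref{loc}) give $\e\|f^L\|_\infty\lesssim\e^{1/2}$ on $[0,T]$. In view of the second bound in (\ref{L4}), it remains to show that $\int_0^T\|f^L\|^2\to0$.

Consider the Laplace transform $\hat f(s)=(s+\cL_0)^{-1}f^L(0)$ on a line $\re s=C'$, with $C'$ large and fixed. We use Proposition \ref{res} with $U=0$ and $\Pi=0$. Since $\cP f^L(0)=0$, (\ref{conv}) and (\ref{interp}) show that $\|\hat f(s)\|\to0$ uniformly on bounded parts of the line.

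Given $j\ge1$, the resolvent has norm at most $1/j$ when $|s|\ge\varrho_j$ and $\e$ is small. The identity $\hat f(s)=\hat f(s+j)+j(s+\cL_0)^{-1}\hat f(s+j)$ then gives $\|\hat f(s)\|\le2\|\hat f(s+j)\|$. By Plancherel's theorem,
\[
\int_{|s|\ge\varrho_j}\|\hat f(s)\|^2|ds|\lesssim\int_0^\infty e^{-2(C'+j)t}\|f^L\|^2dt\lesssim1/j .
\]
Let $\e\to0$ and then $j\to\infty$.
\epf

\section{Stability: the remainder}

On a time interval $I$ and for $\sigma\ge0$, we measure solutions and data by
\begin{align*}
X_\sigma(f)&=\sup_Ie^{\sigma t}N(f)+\big\|e^{\sigma t}\tn f\big\|_{L^2(I)},\\
Z_\sigma(S,r)&=\|e^{\sigma t}\cD\|_{L^2(I)}+\sup_Ie^{\sigma t}\big(\e^3\|\nu^{-1}S\|_\infty+\e\|r\|_\infty\big).
\end{align*}
Put $[f]_I=(\int_I\|f\|_4^4dt)^{1/4}+\sup_I\e\|f\|_\infty$. By (\ref{J}) and (\ref{L4}),
\begin{equation}\label{bil}
\begin{gathered}
Z_0(\e^{-1}mJ(f,g))\lesssim[f]_I[g]_I,\qquad[f]_I\lesssim X_0(f),\\
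Z_\sigma(\e^{-1}mJ(f,g))\lesssim X_\sigma(f)X_\sigma(g).
\end{gathered}
\end{equation}
On an interval $I$ of length at most one starting at $t_1$, Lemmas \ref{gard} and \ref{sup} and Gronwall's inequality give, for the linear problem,
\begin{equation}\label{unit}
X_0(f)\lesssim N(f(t_1))+Z_0(S,r).
\end{equation}
All nonlinear problems below are solved by the contraction principle, using (\ref{bil}). The last sentence of Theorem \ref{main} then follows from Lemma \ref{pos}. We begin with large data.

\begin{proposition}\label{finite}
Let $\|f_0^\e-f_0\|+\e\|f_0^\e\|_\infty\to0$, and let $V$ be a regular solution of (\ref{OB}) with $V(0)=\cP f_0$. For every $T$ and all small $\e$, the solution $f^\e$ of (\ref{feq}), with $c=0$ and datum $f_0^\e$, exists on $[0,T]$. Moreover
\[
\int_0^T\|f^\e-V\|^2dt+\sup_{[0,T]}\e\|f^\e\|_\infty\to0 .
\]
\end{proposition}

\pf{Proposition \ref{finite}}
Let $\eta>0$. Choose $t_0\in(0,1)$ so that $\|V(t+t_0)-V(t)\|\le\eta$ on $[0,T]$, and let $f^a$ be the expansion built on $V(\cdot+t_0)$. Choose $f_*$ as in Lemma \ref{layer} with $\|f_*-(f_0-\cP f_0)\|\le\eta$. This is possible because $\cP$ is bounded in $\|\cdot\|$ and preserves smoothness. The remainder $R=f^\e-f^a-f^L$ satisfies $N(R(0))\le2\eta+o(1)$ and
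\[
(\partial_t+\cL_0)R=\e^{-1}m\big[J(R,R)+2J(f^a+f^L,R)+J(2f^a+f^L,f^L)\big]-S^a ,
\]
with boundary datum $-r^a$. By Lemmas \ref{exp} and \ref{layer} and by (\ref{bil}), the terms not containing $R$ are $o(1)$ in $Z_0$.

Divide $[0,T]$ into intervals $I$ of length at most one on which, for small $\e$, $[f^a+f^L]_I$ is so small that the term linear in $R$ is absorbed in (\ref{unit}). The number of intervals depends only on $T$ and $\int_0^{T+1}\|V\|_4^4$, and not on $\eta$. If $\eta$ is small, contraction on the successive intervals gives a solution with $X_0(R)\le C\eta+o(1)$ on $[0,T]$, where $C$ does not depend on $\eta$. By uniqueness, $f^\e$ does not depend on $\eta$ either. Let $\e\to0$ and then $\eta\to0$.
\epf

In the next two propositions, $f_s$ is any time-independent solution of (\ref{feq}), in its moving frame, whose horizontal derivatives of order at most two are bounded by $K$ in $\|\cdot\|_\infty$. We write $\cL=\cL_{f_s}$. We say that an operator \emph{has bound $K$ at $s$} if the corresponding problem (\ref{lin}) is uniquely solvable with $\tn f\le K\cD$. Constants may now depend on $K$ and $\sigma$. The smallness required of $\e$ depends only on the bound for $\|f_s\|_\infty$ and on an upper bound for $\sigma$.

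\begin{proposition}\label{stab}
Let $\ell$ be a real linear map into $\R^2$ with $|\ell(f)|\le K\|f\|_0$, and let $\Pi_\e f=-\ell(f)\cdot\nabla f_s$. Suppose that $\cL+\Pi_\e$ has bound $K$ on $\{\re s\ge-\sigma\}$, where $\sigma>0$. Then the conclusion of Theorem \ref{main}(ii) holds, with $\delta$ and $C$ depending only on $K$ and $\sigma$.
\end{proposition}

\pf{Proposition \ref{stab}}
We first show that solutions of $(\partial_t+\cL+\Pi_\e)f=S$, $r=0$, satisfy
\begin{equation}\label{global}
X_\sigma(f)\lesssim N(f(0))+Z_\sigma(S)\qquad\text{on }I=[0,\infty).
\end{equation}
Let $\chi(t)$ be a smooth cutoff, equal to $0$ near $t=0$ and to $1$ for $t\ge1$. Then $\chi f$ has zero initial value and source $\chi S+\chi'f$, and $f$ is controlled on $[0,1]$ by (\ref{unit}). For large $\re s$, the Laplace transform of $\chi f$ is the resolvent applied to the transform of this source. This expression continues holomorphically to $\re s>-\sigma$. By the Paley--Wiener theorem, $\|e^{\sigma t}\|f\|\,\|_{L^2}$ is bounded by the right side of (\ref{global}). Lemmas \ref{gard} and \ref{sup}, applied to $e^{\sigma t}f$, give (\ref{global}).

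Now look for the solution in the form $f=\tau_{a(t)}f_s+R$, with $a(t)=\int_0^t\ell(R)\,dt'$. The equation becomes
\[
(\partial_t+\cL+\Pi_\e)R=\e^{-1}mJ\big(R+2(\tau_af_s-f_s),R\big)+\ell(R)\cdot\nabla(\tau_af_s-f_s),
\]
with $R(0)=f_0-f_s$ and $r=0$. We have $\sup|a|\lesssim X_\sigma(R)$. Also, $\tau_af_s$ and its horizontal gradient are Lipschitz in $a$ for the norm $\|\cdot\|_\infty$. By (\ref{J}) and (\ref{bil}), the right side is $O(X_\sigma(R)^2)$ in $Z_\sigma$, and its Lipschitz constant on a small ball is of the order of the radius. So (\ref{global}) gives a solution with $X_\sigma(R)\lesssim N(f_0-f_s)$. Finally, $a(t)$ has a limit, and $|a(t)-a(\infty)|\lesssim e^{-\sigma t}X_\sigma(R)$.
\epf

\begin{proposition}\label{unst}
Suppose that $\cL$ has bound $K$ on a line $\re s=\sigma>0$, and on a circle $\mathcal C\subset\{\re s\ge2\sigma\}$ of length at most $K$. Let $f_*$ be real, of zero mass, with $N(f_*)\le K$ and
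\begin{equation}\label{riesz}
\Big\|\oint_{\mathcal C}(s+\cL)^{-1}f_*\,ds\Big\|\ge1/K .
\end{equation}
Let $\delta\le\delta(K,\sigma)$, and let $f_s+R$ be the solution with $R(0)=\zeta f_*$. For every sufficiently small $\zeta>0$ there is an integer $n$ such that the solution exists on $[0,n]$ and
\[
N(R(n))>\delta,\qquad\sup_{[0,n]}N(R)+\int_0^n\tn R\,dt\lesssim\delta .
\]
\end{proposition}

\pf{Proposition \ref{unst}}
We have $(\partial_t+\cL)R=\e^{-1}mJ(R,R)$. By (\ref{bil}) and (\ref{unit}), if $N(R(j))\le\delta$, the solution extends to $[j,j+1]$ with $X_0(R)\lesssim N(R(j))$ there. Suppose that $n\ge2$ and $N(R(j))\le\delta$ for all integers $j<n$. Then $N(R)\lesssim\delta$ on $[0,n]$, and so $\|\nu^{-1/2}J(R,R)\|\lesssim\delta\tn R$.

Put $W=\|e^{-\sigma t}\tn R\|_{L^2(0,n)}$. Cut $R$ off smoothly within $[0,1]$ and $[n-1,n]$, where it is $O(\zeta)$ and $O(\delta)$ respectively. Plancherel's theorem on $\re s=\sigma$, followed by Lemma \ref{gard}, gives $W\lesssim\zeta+e^{-\sigma n}\delta+\delta W$. Hence
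\[
W\lesssim\zeta+e^{-\sigma n}\delta .
\]

The function $\hat R(s)=\int_0^ne^{-st}R\,dt$ is entire, and
\begin{equation}\label{Rhat}
(s+\cL)\hat R(s)=\zeta f_*-e^{-sn}R(n)+\e^{-1}m\int_0^ne^{-st}J(R,R)\,dt .
\end{equation}
Apply $(s+\cL)^{-1}$ and integrate over $\mathcal C$. The left side integrates to zero, so (\ref{riesz}) gives $\zeta\lesssim e^{-2\sigma n}\delta+\delta W$. Therefore $\zeta\lesssim e^{-\sigma n}\delta$.

This bounds $n$, so there is a first integer $n$ with $N(R(n))>\delta$. For this $n$ we have $W\lesssim e^{-\sigma n}\delta$. The Cauchy--Schwarz inequality then gives $\int_0^n\tn R\,dt\lesssim\delta$.
\epf

\pf{Theorem \ref{main}(ii)--(iv)}
By (\ref{Y3}), $f_s$ has the required regularity, and $\mu\lesssim\e^{1/2}$ for $q=f_s$.

Let $U$ be stable. Then $\cA-\Pi$ has no spectrum in some half plane $\re s\ge-\sigma$. Since $\Pi_\e-\Pi=O(\e^{1/2})$, Propositions \ref{res} and \ref{stab} give (ii).

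For (iii), choose $T$ such that $V(t)$ is within $\delta/4$ of a translate of $U$ for $t\ge T$. By Proposition \ref{finite}, for small $\e$ there is $t\in[T,T+1]$ at which $f^\e(t)$ is within $\delta$ of a translate of $f_s$ in the norm $N$. Then (ii) applies from that time on.

Let $U$ be unstable. Take an eigenvalue $s_0$ with $\re s_0>0$, and an eigenfunction $W_0$, real if $s_0$ is real. Let $\mathcal C$ be a small circle around $s_0$. Choose $\sigma\in(0,\re s_0/4)$ so that the line $\re s=\sigma$ contains no eigenvalue. Let $f_*$ be $\re W_0$ truncated to $|v|\le\varrho$, minus the multiple of $1_{|v|\le\varrho}$ that gives zero mass. For $\varrho$ large and fixed, the Riesz projection of $\cP f_*$ at $s_0$ is bounded away from zero. So Proposition \ref{res}, with $\Pi=0$, gives all the hypotheses of Proposition \ref{unst}. The data $f_s+\zeta f_*$ have $F_0\ge0$, because $1+\e f_s\ge\frac12$ for $|v|\le\varrho$.

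It remains to show that $f(n)$ is far from every translate of $f_s$. Apply Lemma \ref{dual} to (\ref{Rhat}) at $s=0$, with $\Phi\in\ker\cA^*$. This gives
\[
|\ell(R(n))|\lesssim\zeta+\delta^2+\e^{1/2}\delta .
\]
Suppose that $N(f(n)-\tau_af_s)\le\eta\delta$ for some $a$. Then $\|\tau_aU-U\|\lesssim\delta+\e^{1/2}$. The translations fixing $U$ also fix $f_s$, so we may take $a\in\mathfrak a$ and $|a|$ small. By (\ref{Y3}),
\[
\ell(\tau_af_s-f_s)=a+O(|a|^2+\e^{1/2}|a|).
\]
Hence $|a|\lesssim\eta\delta+|\ell(R(n))|$, and
\[
\delta<N(R(n))\lesssim\eta\delta+|a|\lesssim(\eta+\delta+\e^{1/2})\delta+\zeta .
\]
This is impossible if $\eta$, $\delta$, $\e$ and $\zeta/\delta$ are small. Thus (iv) holds, with $\eta\delta$ in place of $\delta$.
\epf

\section{The bifurcation}

In this section $c=0$, and $\cA$ is the linearization at $U_{\lambda_c}$. We first recall the hydrodynamic bifurcation, which is due to Yudovich \cite{Iu}, in the form we need.

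Put $\lambda'=\frac52\lambda_c-G>0$. The operator $\cA$ is self-adjoint and nonpositive for the product
\[
\ip{W,W}=\int|w|^2+\frac G{\lambda'}\int\big(\tfrac52\vartheta^2-\vartheta_\Omega^2\big),\qquad W=(w,\vartheta).
\]
Its kernel is translation invariant and contains no nonzero function independent of $(x,y)$. So it is spanned by two orthonormal functions $e^\pm$ with wave vectors $\pm\xi_0\neq0$. We take $e^+$ even and $e^-$ odd under the half turn about the $z$ axis; they differ by a translation of a quarter period. Let $\ell^\pm(f)=\ip{\cP f,e^\pm}$, $\Pi^\pm f=\ell^\pm(f)e^\pm$ and $\Pi=\Pi^++\Pi^-$. Then $\cA-\Pi$ has no spectrum in a half plane $\re s\ge-\sigma_0$, with $0<\sigma_0<\frac12$.

Write (\ref{OB}) as $\partial_tV+\mathcal O(V)=0$, and let $\cB$ be its bilinear convection term. By the implicit function theorem, the problem
\[
\mathcal O(V)+\Pi V=\alpha e^+
\]
has a unique solution $V(\alpha,\lambda)$ near $U_{\lambda_c}$. It is smooth, even, and holomorphic in a complex neighbourhood of $(0,\lambda_c)$. It solves the stationary O-B equations with force $\beta_0e^+$, where $\beta_0=\alpha-\ell^+(V)$. A translation by half a period changes the sign of $e^+$. So $\beta_0=\alpha\Gamma_0(\alpha^2,\lambda)$, with $\Gamma_0$ holomorphic and $\Gamma_0(0,\lambda_c)=0$.

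Let $e^+=(w,\vartheta)$ and $\cB_0=\cB(e^+,e^+)$. The latter is orthogonal to $e^\pm$, since its wave vectors are $0$ and $\pm2\xi_0$. Thus $V=U_\lambda+\alpha e^++\alpha^2\cA^{-1}\cB_0+O(|\alpha|^3+|\alpha||\lambda-\lambda_c|)$. Pair the equation with $e^+$, and use that $\ip{\cB(W,W'),W''}$ is antisymmetric in $W',W''$. At $(0,\lambda_c)$ we get
\begin{equation}\label{signs}
\partial_\lambda\Gamma_0=-\frac{5G}{2\lambda'}\int w_z\vartheta<0,\qquad\partial_1\Gamma_0=-\ip{\cB_0,\cA^{-1}\cB_0}>0 .
\end{equation}
Indeed, $\lambda'\int w_z\vartheta=\hat\kappa\int|\nabla\vartheta|^2>0$. The horizontal mean of $w_z\vartheta$ vanishes at the walls, so it is not constant. Its $z$ derivative is the horizontal mean of $w\cdot\nabla\vartheta$, and therefore $\cB_0\ne0$.

\medskip
\pf{Theorem \ref{onset}}
\emph{The branches.} We solve
\begin{equation}\label{LS}
Df-\e^{-2}mLf-\e^{-1}mJ(f,f)+\Pi f=\alpha e^+,
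\end{equation}
with the boundary condition (\ref{feq}), for complex $(\alpha,\lambda)$ in a small polydisc independent of $\e$. Let $f^a$ be given by Lemma \ref{exp} for $V(\alpha,\lambda)$, with $Z=\beta_0e^+$. Then $R=f-f^a$ satisfies
\[
(\cL_{f^a}+\Pi)R=-S^a-\e\Pi f_2+\e^{-1}mJ(R,R).
\]
We repeat the iteration used for (\ref{Req}), with $c=0$ and with Proposition \ref{res} applied at $U=V(\alpha,\lambda)$. It gives a solution with $Y_3(R)\lesssim\e^{1/2}$ and $\|R\|_0\lesssim\e$, uniformly in the polydisc. The solution is holomorphic in $(\alpha,\lambda)$, being a uniform limit of holomorphic iterates, and it is real for real parameters.

The difference of two solutions of (\ref{LS}) near $U_{\lambda_c}$ solves a homogeneous linear problem, so it vanishes by Proposition \ref{res}. Uniqueness shows that $f$ is even, and that it is independent of $(x,y)$ when $\alpha=0$. It also shows that changing the sign of $\alpha$ translates $f$ by half a period. Consequently
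\[
\beta_\e:=\alpha-\ell^+(f)=\alpha\Gamma_\e(\alpha^2,\lambda),
\]
and $f$ is a stationary solution of (\ref{feq}) exactly when $\beta_\e=0$. Conversely, a stationary solution near $U_{\lambda_c}$ can be translated so that $\ell^-(f)=0$. It then solves (\ref{LS}) with $\alpha=\ell^+(f)$.

We have $\beta_\e-\beta_0=O(\e)$ on the polydisc. By Cauchy's estimates, $\Gamma_\e-\Gamma_0=O(\e)$ in $C^2$ on a smaller one. By (\ref{signs}), $\Gamma_\e(0,\cdot)$ has a single zero $\lambda_\e=\lambda_c+O(\e)$ near $\lambda_c$. The zero set of $\Gamma_\e$ is a graph on which $\alpha^2/(\lambda-\lambda_\e)$ lies between two positive constants. This gives the solutions in (a) and (b), and no others. They are nonnegative by Lemma \ref{pos}. Moreover
\begin{equation}\label{slope}
\begin{aligned}
\partial_\alpha\beta_\e&=\Gamma_\e(0,\lambda)\simeq\lambda_\e-\lambda&&\text{on the laminar branch},\\
\partial_\alpha\beta_\e&=2\alpha^2\partial_1\Gamma_\e\simeq\lambda-\lambda_\e&&\text{on the rolls},
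\end{aligned}
\end{equation}
where $\simeq$ means that the ratio lies between two positive constants.

\emph{The spectrum.} Let $f_s$ be one of these even solutions, $\cL=\cL_{f_s}$, and $\mathcal R(s)=(s+\cL+\Pi)^{-1}$. If $\delta_0$ and $\e_0$ are small, Proposition \ref{res} at $U=U_{\lambda_c}$ bounds $\mathcal R(s)$ uniformly for $\re s\ge-\sigma_0$. The operators $\cL$ and $\Pi$ preserve parity. On even data,
\[
(s+\cL)^{-1}=\mathcal R(s)+\frac{\mathcal R(s)\Pi^+\mathcal R(s)}{E(s)},\qquad E(s)=1-\ell^+(\mathcal R(s)e^+),
\]
whenever $E(s)\ne0$. By (\ref{conv}) and the bound for large $|s|$, the function $E$ is uniformly close to $s/(s+1)$ on the half plane. By Rouch\'e's theorem it has exactly one zero $s_+$ there. This zero is real and close to $0$, and
\[
|E(s)|\gtrsim\min(1,|s-s_+|),\qquad E(0)\simeq-s_+ .
\]
Differentiating (\ref{LS}) gives $\partial_\alpha f=\mathcal R(0)e^+$, so $E(0)=\partial_\alpha\beta_\e$. By (\ref{slope}), $s_+\simeq\lambda-\lambda_\e$ on the laminar branch and $s_+\simeq-(\lambda-\lambda_\e)$ on the rolls.

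\emph{The laminar solution.} Here $\mathcal R(s)$ commutes with translations. So the same formula holds on odd data, with $\Pi^-$ and the same function $E$. If $\lambda<\lambda_\e$, Proposition \ref{stab} applies with $\ell=0$, $\sigma=|s_+|/2$ and $K\lesssim1/|s_+|$.

If $\lambda>\lambda_\e$, we use Proposition \ref{unst} with $\sigma=s_+/4$ and $\mathcal C=\{|s-s_+|=s_+/2\}$. Let $f_*$ be $e^+$ truncated to a large fixed ball of velocities. The contour can be deformed to $|s|=\sigma_0/2$. There Proposition \ref{res}, with $\Pi=0$, shows that the integral in (\ref{riesz}) is close to $2\pi i\,e^+$. So (\ref{riesz}) holds. The data are nonnegative as before, and $f_s$ has no other translates.

\emph{The rolls.} Let $d=\xi_0/|\xi_0|$ and $e=-d\cdot\nabla f_s$. This function is odd, $\cL e=0$, and $|\ell^-(e)|=|\xi_0|\alpha$. Define $\ell(f)=d\,\ell^-(f)/\ell^-(e)$. Its norm is $O(1/\alpha)$, and
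\[
\Pi_\e f=\ell^-(f)\,\frac e{\ell^-(e)}=\ell^-(f)\,\mathcal R(0)e^-,
\]
because $(\cL+\Pi)e=\ell^-(e)e^-$. By (\ref{conv}) and (\ref{interp}), $\mathcal R(0)e^-$ is close to $e^-$ in $\|\cdot\|$. So $\Pi_\e$ is a small perturbation of $\Pi^-$, uniformly in $\alpha$. On odd data, $\cL+\Pi_\e$ therefore has a uniform bound for $\re s\ge-\sigma_0$. On even data $\Pi_\e$ vanishes, and $\cL$ has bound $O(1/|s_+|)$ for $\re s\ge-|s_+|/2$. Proposition \ref{stab} applies with $\sigma=|s_+|/2$ and $K\lesssim1/|s_+|$. This completes the proof.
\epf

\end{document}
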